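\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}^d}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

\title{Viscosity and minimax solutions for the Hamilton--Jacobi equation of
macroscopic fluctuation theory and related large deviations}
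\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a comparison principle for semicontinuous viscosity solutions of the
Hamilton--Jacobi equation of macroscopic fluctuation theory for lattice gases
with exclusion on the torus. The dimension and the number of species are
arbitrary. The mobility and the diffusivity are matrix-valued and merely
continuous, and no Einstein relation, geodesic convexity, or uniqueness for the
hydrodynamic equation is assumed. Following an idea of Bayraktar, Gomoyunov, and
Keller, we obtain comparison by showing that viscosity solutions are minimax
solutions. We also prove existence, comparison for the resolvent equation of Feng
and Kurtz, and a stability theorem for nonlinear generators. As an application,
we establish a large deviation principle, with matching upper and lower bounds,
for multi-species exchange processes with many particles per site, whose
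hydrodynamic equations are cross-diffusion systems.
\end{abstract}

\section{Introduction}

We study the Hamilton--Jacobi equation that governs large deviations of diffusive
lattice gases. For one species with exclusion, the state is a density
$\rho\colon\TT\to[0,1]$, and the Hamiltonian of macroscopic fluctuation theory is
\begin{equation}\label{mft}
 \mathcal H(\rho,p)=\int_{\TT}\nabla p\cdot
 \bigl(\chi(\rho)(\nabla p+\mathsf b)-D(\rho)\nabla\rho\bigr)\,dx ,
\end{equation}
where $\chi$ is the mobility, $D$ the diffusivity, and $\mathsf b$ an external
field. The program of Feng and Kurtz \cite{FK} reduces large deviations to the
convergence of nonlinear generators and a comparison principle for the limiting
Hamiltonian. Our aim is to prove this comparison principle for \eqref{mft} and
for its multi-species versions.

A review of macroscopic fluctuation theory is given in \cite{MFT}. Its rate
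function was derived by probabilistic methods for exclusion processes in
\cite{KOV,QRV,BLM}; see \cite{BFG} for non-gradient lattice gases and \cite{FG}
for conservative stochastic equations. On the Hamilton--Jacobi side, \cite{FK}
treats models with constant or linear mobility. The abstract theorems in
\cite{FKa,CKT} concern gradient flows that satisfy a contraction property or an
evolution variational inequality. For nonlinear mobilities, such a structure is
known for scalar concave $\chi$ under a condition linking $\chi$, $D$, and $d$
\cite{CLSS}. Feng, Mikami, and Zimmer \cite{FMZ} proved comparison for a
one-dimensional equation with logarithmic diffusion, using its special structure.
Recently, Giardin\`a and Sasamoto \cite{GS1,GS2} studied large deviations on a
fixed lattice in the limit of large spin, and recovered macroscopic fluctuation
theory by a formal computation. To our knowledge, no comparison principle was
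available for \eqref{mft} with general $\chi$ and $D$, even smooth ones.

We prove comparison in every dimension, assuming only that $D$ and
$\chi(\rho)/(\rho(1-\rho))$ are continuous and positive definite on $[0,1]$
(Theorem \ref{T:main} and Corollary \ref{C:resolvent}). This generality is
natural for non-gradient models, whose transport coefficients are matrices given
by variational formulas. The result also holds for any number of species, when
the diffusion operator is in general neither monotone nor order preserving.

The route is taken from Bayraktar, Gomoyunov, and Keller \cite{BGK}, who build on
\cite{BK} and on Subbotin's theory \cite{Su}. In \cite{BGK}, coercivity of an
unbounded operator makes sets of trajectories compact, test functions carry a
singular component, and viscosity solutions are shown to be unique by identifying
them with minimax solutions. The hypotheses of \cite{BGK} fail here: the operator
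is not monotone, and the Hamiltonian is discontinuous and quadratic in $\nabla p$.
We therefore prove the equivalence by different means. For subsolutions, we
construct smooth barriers from finite-dimensional control problems, in the spirit
of Fleming and Vermes \cite{FV}. For supersolutions, we penalize the relative
entropy with respect to a given trajectory. The use of relative entropy in
hydrodynamics goes back to Yau \cite{Yau}. Here it is multiplied by a large
constant, so that it acts as a feedback control and absorbs the errors caused by
the coefficients. This is why no Lipschitz continuity and no uniqueness for the
controlled equation are needed.

The same barriers give a stability theorem for nonlinear generators of Markov
chains. We apply it to multi-species exchange processes on $n^d$ sites with
$K_n\gg n^2$ particles per site and obtain a full large deviation principle on
path space (Theorem \ref{T:exchange}). The limiting equations include the
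cross-diffusion system of \cite{BE}. For that system, weak--strong uniqueness is
known \cite{HB}, but we are not aware of a uniqueness theorem for weak solutions.

We do not treat boundary reservoirs, or unbounded densities, for which
pathologies can occur \cite{He}. We also do not prove convergence of generators
for models with a bounded number of particles per site.

\section{Setting}

Fix $T>0$, $d\ge1$, and $m\ge2$. Vacancies count as one of the $m$ species. Let
$Z:=\{z\in[0,1]^m\colon\sum_iz_i=1\}$, and let $E$ be the set of measurable maps
from the unit torus $\TT$ to $Z$, modulo null sets. We write $\|\cdot\|$ and
$\ip\cdot\cdot$ for the norm and the inner product of $L^2(\TT)$, for functions
with values in any Euclidean space. The set $E$ carries the weak topology of
$L^2$, which is compact and is metrized by the norm of $H^{-1}$. Topological
terms refer to this topology unless the word \emph{strong} is used, which refers
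to $\|\cdot\|$.

The rows of $\xi\in\R^{m\times d}$ are denoted by $\xi_i$, and
$\sqrt z\,\xi:=(\sqrt{z_i}\,\xi_i)_i$. For $z\in Z$, put
\[
 Y_z:=\Bigl\{\zeta\in\R^{m\times d}\colon\sum_i\sqrt{z_i}\,\zeta_i=0,\
 \zeta_i=0\text{ if }z_i=0\Bigr\},\qquad
 (R_z\xi)_i:=\sqrt{z_i}\Bigl(\xi_i-\sum_jz_j\xi_j\Bigr).
\]
Thus $R_z\xi$ is the orthogonal projection of $\sqrt z\,\xi$ onto $Y_z$. The
entropy and the Fisher information of $\rho\in E$ are
\[
 S(\rho):=\int_{\TT}\sum_i\rho_i\log(m\rho_i)\,dx,\qquad
 I(\rho):=\|g(\rho)\|^2,\quad g(\rho):=2\nabla\sqrt\rho ,
\]
with $I(\rho):=\infty$ if $\sqrt\rho\notin H^1$. The function $S$ takes values in
$[0,\log m]$ and is convex, lower semicontinuous, and strongly continuous. If
$I(\rho)<\infty$, then $g(\rho)\in Y_\rho$ a.e. and
$\nabla\rho=\sqrt\rho\,g(\rho)$.

For $(t,x,z)\in[0,T]\times\TT\times Z$, let $a(t,x,z)$ and $c(t,x,z)$ be linear
operators on $\R^{m\times d}$ and let $b(t,x,z)\in\R^{m\times d}$. Let
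$f\colon[0,T]\times E\to\R$. The following hypotheses are in force throughout.

\smallskip
$\mathbf H(a,b,c)$: (i) The maps $a$, $b$, $c$ are continuous, and $a$ is
symmetric.

(ii) Ellipticity: There are $0<\lambda\le\Lambda$ such that
$|a|,|b|,|c|\le\Lambda$, $\zeta\cdot a\zeta\ge\lambda|\zeta|^2$, and
$\zeta\cdot c\zeta\ge\lambda|\zeta|^2$ for all $\zeta$.

(iii) Compatibility: At every $(t,x,z)$, we have $aY_z\subset Y_z$,
$cY_z\subset Y_z$, and $b\in Y_z$.

$\mathbf H(f)$: The function $f$ is continuous.

\smallskip
Below, the coefficients are evaluated at $(t,x,\rho(x))$. For $\rho\in E$ with
$I(\rho)<\infty$, $p\in H^1(\TT;\R^m)$, and $\kappa\in\R$, define
\begin{equation}\label{F}
 F(t,\rho,p,\kappa):=\ip{\zeta}{a\zeta+b-c\,g(\rho)}+f(t,\rho),\qquad
 \zeta:=R_\rho\nabla p+\kappa g(\rho).
\end{equation}
This is the Hamiltonian evaluated at the formal gradient $p+\kappa\log\rho$. If
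$I(\rho)=\infty$, we put $F:=-\infty$ for $\kappa>0$ and $F:=+\infty$ for
$\kappa<0$. Given $h\in C(E)$, we study the equation
\begin{subequations}\label{TVP}
\begin{equation}\label{HJ}
 \partial_tu(t,\rho)+F(t,\rho,\partial_\rho u(t,\rho),0)=0,
 \qquad(t,\rho)\in[0,T)\times E,
\end{equation}
with the terminal condition
\begin{equation}
 u(T,\rho)=h(\rho),\qquad\rho\in E.
\end{equation}
\end{subequations}

\begin{remark}\label{R:pairs}
Put $\zeta_{ij}:=\sqrt{z_j}\,\zeta_i-\sqrt{z_i}\,\zeta_j$ and
$\zeta_\ast:=\sum_i\sqrt{z_i}\,\zeta_i$. By Lagrange's identity,
$|\zeta|^2=|\zeta_\ast|^2+\sum_{i<j}|\zeta_{ij}|^2$. For $i<j$, let $a_{ij}$ and
$c_{ij}$ be positive definite $d\times d$ matrices, with $a_{ij}$ symmetric, and
let $b_{ij}\in\R^d$, all continuous in $(t,x,z)$. Set
\[
 \zeta\cdot a\zeta':=\zeta_\ast\cdot\zeta'_\ast
 +\sum_{i<j}\zeta_{ij}\cdot a_{ij}\zeta'_{ij},\qquad
 \zeta\cdot b:=\sum_{i<j}\sqrt{z_iz_j}\,\zeta_{ij}\cdot b_{ij},
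\]
and define $c$ like $a$. These expressions vanish for $\zeta\perp Y_z$ and
$\zeta'\in Y_z$, so $\mathbf H(a,b,c)$ holds. For $f=0$,
\[
 F(t,\rho,p,0)=\sum_{i<j}\int_{\TT}\nabla(p_i-p_j)\cdot
 \Bigl(\rho_i\rho_j\bigl(a_{ij}\nabla(p_i-p_j)+b_{ij}\bigr)
 -c_{ij}(\rho_j\nabla\rho_i-\rho_i\nabla\rho_j)\Bigr)dx .
\]
For $m=2$, this is \eqref{mft} with $\chi=\rho_1(1-\rho_1)a_{12}$, $D=c_{12}$, and
$b_{12}=a_{12}\mathsf b$.
\end{remark}

\begin{definition}
For $0\le t_0\le t_1\le T$ and $\sigma\in E$, let $\cX(t_0,t_1,\sigma)$ be the
set of pairs $(\rho,w)$, called trajectories, such that $\rho\in C([t_0,t_1],E)$,
$\rho(t_0)=\sigma$, $w$ is measurable with $w\in Y_\rho$ a.e.,
\[
 \cE(\rho,w):=\int_{t_0}^{t_1}\bigl(I(\rho(t))+\|w(t)\|^2\bigr)dt<\infty,
\]
and $\partial_t\rho+\dv(\sqrt\rho\,w)=0$ in the sense of distributions. The
action of a trajectory is
\[
 \cA(\rho,w):=\int_{t_0}^{t_1}L\bigl(t,\rho(t),g(\rho(t)),w(t)\bigr)dt,\qquad
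 L(t,\rho,g,w):=\tfrac14\|a^{-1/2}(w-b+cg)\|^2-f(t,\rho).
\]
\end{definition}

The function $L$ is defined for all $g,w\in L^2$ and is jointly strongly
continuous. We fix $C_0$ such that
\begin{equation}\label{C0}
 |L(t,\rho,g,w)|\le\tfrac12C_0(1+\|g\|^2+\|w\|^2).
\end{equation}
With $g=g(\rho)$ and $\zeta$ as in \eqref{F}, completing the square gives
\begin{equation}\label{Legendre}
 \ip\zeta w-L(t,\rho,g,w)
 =F(t,\rho,p,\kappa)-\tfrac14\|a^{-1/2}(w-b+cg-2a\zeta)\|^2 .
\end{equation}

\section{Minimax and viscosity solutions}

This section contains the two notions of solution and the main results. Theorems
\ref{T:minimax} and \ref{T:equiv} are proved in Section \ref{S:proof}, after some
preparation in Section \ref{S:aux}.

\subsection{Minimax solutions}

Since the Hamiltonian is convex in $p$, we state the minimax property in the form
of viability and invariance (cf. \cite{Su,Fr}).

\begin{definition}
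Let $u\colon[0,T]\times E\to\R$ be bounded.

(i) It is a minimax subsolution of \eqref{HJ} if it is upper semicontinuous and,
for all $t_0<t_1$ and $\sigma\in E$, some $(\rho,w)\in\cX(t_0,t_1,\sigma)$
satisfies
\begin{equation}\label{msub}
 u(t_0,\sigma)\le u(t_1,\rho(t_1))-\cA(\rho,w).
\end{equation}

(ii) It is a minimax supersolution of \eqref{HJ} if it is lower semicontinuous
and, for all $t_0<t_1$ and $\sigma\in E$, every $(\rho,w)\in\cX(t_0,t_1,\sigma)$
satisfies
\begin{equation}\label{msuper}
 u(t_0,\sigma)\ge u(t_1,\rho(t_1))-\cA(\rho,w).
\end{equation}

(iii) It is a minimax solution of \eqref{TVP} if (i) and (ii) hold and
$u(T,\cdot)=h$.
\end{definition}

\begin{theorem}\label{T:minimax}
For every $h\in C(E)$, the function
\begin{equation}\label{U}
 U(t,\sigma):=\sup\{h(\rho(T))-\cA(\rho,w)\colon(\rho,w)\in\cX(t,T,\sigma)\}
\end{equation}
is continuous and is a minimax solution of \eqref{TVP}.
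\end{theorem}

\subsection{Viscosity solutions}

A function is called cylindrical if it has the form
$\varphi(t,\rho)=G(t,\ip{p^1(t)}\rho,\dots,\ip{p^l(t)}\rho)$ with smooth $G$ and
smooth $p^j\colon[0,T]\times\TT\to\R^m$. Its gradient is
$\partial_\rho\varphi=\sum_j\partial_jG\,p^j(t)$. Fix any
$\kappa_\ast\in(0,\lambda/(4\Lambda)]$. A test function is a sum
\[
 \psi(t,\rho)=\varphi(t,\rho)+\kappa(t)S(\rho)
\]
with $\varphi$ cylindrical and $\kappa\colon[0,T]\to\R$ smooth. We write
$\psi\in\cT^+$ if $0<\kappa\le\kappa_\ast$, and $\psi\in\cT^-$ if $\kappa<0$. Put
\[
 \cL\psi(t,\rho):=\partial_t\psi(t,\rho)
 +F(t,\rho,\partial_\rho\varphi(t,\rho),\kappa(t)).
\]
Singular terms of this kind are used in \cite{Is,FK}. The bound $\kappa_\ast$
ensures that the entropy term is dissipative. Negative $\kappa$ needs no such
bound, and we do use large negative values.

\begin{definition}
Let $u\colon[0,T]\times E\to\R$ be bounded. Below, extrema are taken over
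$O\times E$, where $O$ is some neighborhood of $t_0$ in $[0,T]$.

(i) It is a viscosity subsolution of \eqref{HJ} if it is upper semicontinuous and
$\cL\psi(t_0,\sigma)\ge0$ whenever $\psi\in\cT^+$ and $u-\psi$ has a maximum at
$(t_0,\sigma)\in[0,T)\times E$.

(ii) It is a viscosity supersolution of \eqref{HJ} if it is lower semicontinuous
and $\cL\psi(t_0,\sigma)\le0$ whenever $\psi\in\cT^-$ and $u-\psi$ has a minimum
at $(t_0,\sigma)\in[0,T)\times E$.

(iii) It is a viscosity solution of \eqref{TVP} if (i) and (ii) hold and
$u(T,\cdot)=h$.
\end{definition}

\begin{theorem}\label{T:equiv}
A function is a viscosity subsolution (resp. supersolution) of \eqref{HJ} if and
only if it is a minimax subsolution (resp. supersolution). In particular, the
notion does not depend on $\kappa_\ast$.
\end{theorem}

These two theorems give our main result.

\begin{theorem}\label{T:main}
If $u$ is a viscosity subsolution and $v$ is a viscosity supersolution of
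\eqref{HJ}, then
\[
 u-v\le\max_E\bigl(u(T,\cdot)-v(T,\cdot)\bigr)\quad\text{on }[0,T]\times E .
\]
For every $h\in C(E)$, the function $U$ is the unique viscosity solution of
\eqref{TVP}.
\end{theorem}

\begin{proof}
By Theorem \ref{T:equiv}, from every $(t_0,\sigma)$ with $t_0<T$ there is a
trajectory along which $u$ satisfies \eqref{msub} with $t_1=T$. Along the same
trajectory, $v$ satisfies \eqref{msuper}. Subtracting gives the inequality, and
hence uniqueness. Existence follows from Theorems \ref{T:minimax} and
\ref{T:equiv}.
\end{proof}

The next statement covers the resolvent equation $u-\gamma^{-1}\mathcal Hu=h$ of
\cite{FK}, which corresponds to $f=\gamma h$.

\begin{corollary}\label{C:resolvent}
Let $a,b,c,f$ be independent of $t$, and let $\gamma>0$. Let $u$ and $-v$ be
bounded and upper semicontinuous on $E$. Suppose that, for time-independent test
functions $\psi=\varphi+\kappa S$,
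\begin{align*}
 \gamma u(\rho)&\le F(\rho,\partial_\rho\varphi(\rho),\kappa)
 &&\text{if $\psi\in\cT^+$ and $\rho$ maximizes $u-\psi$,}\\
 \gamma v(\rho)&\ge F(\rho,\partial_\rho\varphi(\rho),\kappa)
 &&\text{if $\psi\in\cT^-$ and $\rho$ minimizes $v-\psi$.}
\end{align*}
Then $u\le v$.
\end{corollary}

\begin{proof}
The function $e^{-\gamma t}F(\rho,e^{\gamma t}p,e^{\gamma t}\kappa)$ is the
Hamiltonian \eqref{F} for the data $(e^{\gamma t}a,b,c,e^{-\gamma t}f)$. For these
data, use $e^{-\gamma T}\kappa_\ast$ in place of $\kappa_\ast$. If
$e^{-\gamma t}u-\psi$ has a maximum at $(t_0,\sigma)$ with $t_0<T$, then
$\partial_t\psi\ge-\gamma e^{-\gamma t_0}u$ there, and $\sigma$ maximizes
$u-e^{\gamma t_0}\psi(t_0,\cdot)$. So $e^{-\gamma t}u$ is a viscosity
subsolution. Likewise, $e^{-\gamma t}v$ is a viscosity supersolution. Theorem
\ref{T:main} gives $\max(u-v)\le e^{-\gamma T}\max(u-v)$.
\end{proof}

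\section{Chain rule, compactness, and approximation}\label{S:aux}

\begin{lemma}\label{L:semi}
Let $\kappa\in(-\infty,0)\cup(0,\kappa_\ast]$ and let $\pm$ be its sign. Then
\begin{equation}\label{coercive}
 \pm F(t,\rho,p,\kappa)\le C(1+\|\nabla p\|^2)-\tfrac12\lambda|\kappa|I(\rho),
\end{equation}
with $C$ locally uniform in $\kappa$, and $\pm F$ is jointly upper semicontinuous,
with $p\in H^1$. For $\psi\in\cT^\pm$, the function $\pm\cL\psi$ is upper
semicontinuous and bounded above.
\end{lemma}

\begin{proof}
We have $\pm F=-\|B^{1/2}g\|^2+\ip{g}{\ell_1}+\ell_0$. Here $B$ is the symmetric
part of $\pm(\kappa c-\kappa^2a)$, so that $B\ge\frac34\lambda|\kappa|$, and
\[
 \pm\ell_1=(2\kappa a-c^\top)R_\rho\nabla p+\kappa b,\qquad
 \pm\ell_0=\ip{R_\rho\nabla p}{aR_\rho\nabla p+b}+f .
\]
Young's inequality gives \eqref{coercive}. Along a convergent sequence on which
$\pm F$ is bounded below, $I(\rho^k)$ is therefore bounded. Hence $\rho^k\to\rho$
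strongly and $g(\rho^k)\to g(\rho)$ weakly. Then $\ell_0$ converges, $\ell_1$
converges strongly, and $B^{1/2}g$ converges weakly, which proves semicontinuity.
Along such a sequence $S(\rho^k)\to S(\rho)$ as well, and the claim about
$\cL\psi$ follows.
\end{proof}

\begin{lemma}\label{L:chain}
Let $(\rho,w)\in\cX(t_0,t_1,\sigma)$ and $g=g(\rho)$. Then $\rho$ is strongly
continuous, and $S(\rho(t))$ is absolutely continuous with derivative $\ip gw$.
For every test function $\psi$, with
$\zeta=R_\rho\nabla\partial_\rho\varphi+\kappa g$,
\begin{equation}\label{chain}
 \psi(t_1,\rho(t_1))-\psi(t_0,\sigma)-\cA(\rho,w)
 =\int_{t_0}^{t_1}\Bigl(\cL\psi(t,\rho(t))
 -\tfrac14\|a^{-1/2}(w-b+cg-2a\zeta)\|^2\Bigr)dt .
\end{equation}
Moreover, with $C$ depending only on the data,
\begin{equation}\label{energy}
 \cE(\rho,w)\le C\bigl(1+\cA(\rho,w)^+\bigr),\qquad
 \|\rho(t)-\rho(s)\|_{H^{-1}}^2\le\cE(\rho,w)\,|t-s| .
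\end{equation}
\end{lemma}

\begin{proof}
We have $\rho\in L^2(t_0,t_1;H^1)$ and $\|\partial_t\rho\|_{H^{-1}}\le\|w\|$. This
gives strong continuity and the second estimate. For $\delta>0$, the chain rule
in the triple $H^1\subset L^2\subset H^{-1}$ gives
\[
 \frac d{dt}\int_{\TT}(\rho_i+\delta)\log(\rho_i+\delta)\,dx
 =\int_{\TT}\frac{\rho_i}{\rho_i+\delta}\,g_i\cdot w_i\,dx .
\]
Integrating in time and letting $\delta\to0$ proves the formula for $S$. Thus
$\frac d{dt}\psi(t,\rho(t))=\partial_t\psi+\ip\zeta w$, and \eqref{chain} follows
from \eqref{Legendre}. Finally, let $y:=w-b+cg$. Then
$\int\|y\|^2dt\le C(1+\cA^+)$ and
$\ip gw\le-\frac\lambda2\|g\|^2+C(1+\|y\|^2)$. Since $S$ is bounded, the first
estimate follows.
\end{proof}

\begin{lemma}\label{L:compact}
Let $(s_k,\sigma^k)\to(t_0,\sigma)$, and let
$(\rho^k,w^k)\in\cX(s_k,t_1,\sigma^k)$ have bounded actions. Extend all paths by
their initial values to earlier times. Then there is
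$(\rho,w)\in\cX(t_0,t_1,\sigma)$ such that, along a subsequence, $\rho^k\to\rho$
in $C([0,t_1],E)$, $\rho^k(t)\to\rho(t)$ strongly for a.e. $t\in(t_0,t_1)$, and
$\cA(\rho,w)\le\liminf_k\cA(\rho^k,w^k)$.
\end{lemma}

\begin{proof}
Uniform convergence follows from \eqref{energy} and the Arzel\`a--Ascoli theorem.
Interpolation between $H^{-1}$ and $H^1$ gives convergence in
$L^2((t_0,t_1)\times\TT)$. Extend $g(\rho^k)$ and $w^k$ by zero before $s_k$. Along
a subsequence, they converge weakly on $(t_0,t_1)\times\TT$ to $g(\rho)$ and some
$\tilde w$. We have $\sum_i\sqrt{\rho_i}\,\tilde w_i=0$ and
$\partial_t\rho+\dv(\sqrt\rho\,\tilde w)=0$. The fields
$a^{-1/2}(w^k-b+cg(\rho^k))$ also converge weakly, so the inequality for the
actions holds with $\tilde w$. Put $w_i:=\mathbf 1_{\{\rho_i>0\}}\tilde w_i$. This
is the projection of $\tilde w$ onto $Y_\rho$, and it has the same current. Both
$Y_\rho$ and $Y_\rho^\perp$ are invariant under $a$, and $b-cg(\rho)\in Y_\rho$.
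Hence the projection does not increase the action.
\end{proof}

Let $P_s=e^{s\Delta}$ be the heat semigroup, and put
\[
 \omega(\tau):=\int_0^\tau I(P_s\sigma)\,ds=S(\sigma)-S(P_\tau\sigma).
\]
Then $\omega(\tau)\to0$ as $\tau\to0$. The heat flow, with $w=-g$, shows that
$\cX(t_0,t_1,\sigma)$ is non-empty. The next lemma is a version of the
approximation arguments in \cite{QRV,BLM}.

\begin{lemma}\label{L:approx}
Let $t_0<t_1$ and $(\rho,w)\in\cX(t_0,t_1,\sigma)$. For small $\tau>0$, there is
$(\rho^\tau,w^\tau)\in\cX(t_0,t_1,\sigma)$ such that:

{\rm(i)} on $(t_0,t_0+\tau]$, $\rho^\tau(t)=P_{t-t_0}\sigma$ and
$w^\tau=-g(\rho^\tau)$;

{\rm(ii)} on $(t_0,t_1]\times\TT$, the pair is smooth, and each $\rho_i^\tau$ is
positive or identically zero;

{\rm(iii)} as $\tau\to0$, $\rho^\tau(t_1)\to\rho(t_1)$, and the action $\cA^\tau$
of $(\rho^\tau,w^\tau)$ over $[t_0+\tau,t_1]$ tends to $\cA(\rho,w)$.
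\end{lemma}

\begin{proof}
Let $J:=\sqrt\rho\,w$, and extend $(\rho,J)$ by $(\sigma,0)$ before $t_0$. Let
$(\tilde\rho,\tilde J)$ be its convolution in time with a smooth probability
density supported in $(2\tau,3\tau)$. Choose a smooth $\theta$ with
$0\le\theta'\le1$ that equals $t-t_0$ on $[t_0,t_0+\tau]$ and is constant after
$t_0+2\tau$. Put
\[
 \rho^\tau(t):=P_{\theta(t)}\tilde\rho(t),\qquad
 J^\tau(t):=P_{\theta(t)}\tilde J(t)-\theta'(t)\nabla\rho^\tau(t),\qquad
 w_i^\tau:=J_i^\tau/\sqrt{\rho_i^\tau},
\]
with $0/0:=0$. The continuity equation and (i) hold. Property (ii) holds because
the mass of each species is conserved and the heat kernel is positive.

The energy density $\sum_i(|\nabla\rho_i|^2+|J_i|^2)/\rho_i$ is convex in
$(\rho,\nabla\rho,J)$. By Jensen's inequality, $I(P_s\sigma)$ is non-increasing,
so $\tau I(P_\tau\sigma)\le\omega(\tau)$. The energy of the new pair is thus at
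most $4\omega(\tau)$ on $[t_0,t_0+2\tau]$. By Jensen's inequality again, it is at
most $\cE(\rho,w)+\omega(\tau)$ on $[t_0+2\tau,t_1]$.

As $\tau\to0$, we have $\rho^\tau\to\rho$ in $C([t_0,t_1],L^2)$ and $J^\tau\to J$
in $L^2$. Hence every weak limit point of $(g(\rho^\tau),w^\tau)$ has the form
$(g(\rho),\tilde w)$ with $\sqrt\rho\,\tilde w=J$. This implies
$|\tilde w|^2=|w|^2+|\tilde w-w|^2$. Since
$\limsup\cE(\rho^\tau,w^\tau)\le\cE(\rho,w)$, we conclude that $\tilde w=w$ and
that the convergence is strong. This proves (iii).
\end{proof}

\section{Proofs of Theorems \ref{T:minimax} and \ref{T:equiv}}\label{S:proof}

We first construct strict classical supersolutions and subsolutions that are
almost optimal at a prescribed point.

\begin{proposition}\label{P:upper}
Let $t_0<t_1$, $\sigma\in E$, and $\eps>0$. Let $h\colon E\to\R$ be bounded and
upper semicontinuous, and let $M$ be the supremum of $h(\rho(t_1))-\cA(\rho,w)$
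over $\cX(t_0,t_1,\sigma)$. Then there is $\psi=\varphi+\kappa S\in\cT^+$, with
constant $\kappa\le\eps$, such that
\[
 \cL\psi<0\ \text{ on }[0,t_1]\times E,\qquad \psi(t_1,\cdot)\ge h,\qquad
 \psi(t_0,\sigma)\le M+\eps .
\]
\end{proposition}

\begin{proof}
Fix $\kappa\in(0,\kappa_\ast]$. Let $V_k\subset L^2$ be the space of $\R^m$-valued
trigonometric polynomials of degree at most $k$, and let $\pi_k$ be the
orthogonal projection onto $V_k$. For $t\in\R$ and $\xi,q,v\in V_k$, define
\begin{align*}
 F^k(t,\xi,q)&:=\sup_{(s,\rho)\in[0,T]\times E}
 \bigl(F(s,\rho,q,\kappa)-k|t-s|-k\|\xi-\pi_k\rho\|\bigr),\\
 L^k(t,\xi,v)&:=\sup_{q\in V_k}\bigl(\ip qv-F^k(t,\xi,q)\bigr),\qquad
 h^k(\xi):=\max_{\rho\in E}\bigl(h(\rho)-k\|\xi-\pi_k\rho\|\bigr).
\end{align*}
The function $F^k$ is convex in $q$. The functions $F^k$, $h^k$, and $L^k$ (for
those $v$ for which it is finite) are $k$-Lipschitz in $t$ and in $\xi$. Taking a
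constant profile $\rho$ shows that $F^k$ is bounded below in $q$, so
$L^k(t,\xi,0)<\infty$. By \eqref{coercive}, with $C$ independent of $k$,
\begin{equation}\label{Lk}
 F^k\le C(1+\|q\|_{H^1}^2),\qquad
 L^k\ge\frac{\|v\|^2_{H^{-1}}}{4C}-C+k\operatorname{dist}(\xi,\pi_kE).
\end{equation}
For $t\in[-1,t_1]$, let $U^k(t,\xi)$ be the supremum of
$h^k(\xi(t_1))-\int_t^{t_1}L^k(s,\xi(s),\dot\xi(s))\,ds$ over absolutely continuous
curves in $V_k$ starting from $\xi$ at time $t$.

\emph{Step 1: a barrier for fixed $k$.}
The function $U^k$ is finite. Translating curves shows that it is Lipschitz in
$\xi$ with constant $k':=k(T+2)$. For $s>0$, waiting at $\xi$ gives
$U^k(t,\xi)\ge U^k(t+s,\xi)-O(s)$, locally uniformly. By \eqref{Lk},
$k'\|v\|-L^k$ is bounded above, which gives $U^k(t,\xi)\le U^k(t+s,\xi)+O(s)$. So
$U^k$ is locally Lipschitz. Moving with a constant velocity $v$ for a short time
gives $\partial_tU^k+\ip{\partial_\xi U^k}v\le L^k(t,\xi,v)$ at every point of
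differentiability. By Legendre duality,
\[
 \partial_tU^k+F^k(t,\xi,\partial_\xi U^k)\le0\quad\text{a.e.}
\]
Let $G$ be the convolution of $U^k$ with a smooth probability density supported
in $\{0<t<\delta,\ \|\xi\|<\delta\}$, extended smoothly beyond $t_1$. By Jensen's
inequality, $\partial_tG+F^k(t,\xi,\partial_\xi G)\le2k\delta$ on
$[0,t_1]\times V_k$. Note that $F(t,\rho,q,\kappa)\le F^k(t,\pi_k\rho,q)$ and
$h\le h^k\circ\pi_k$. For small $\delta$, the function
\[
 \psi(t,\rho):=G(t,\pi_k\rho)+\kappa(1+t_1-t)+\kappa S(\rho)
\]
therefore has the first two required properties, and
$\psi(t_0,\sigma)\le U^k(t_0,\pi_k\sigma)+\kappa(2+T+\log m)$. As $\kappa$ can be
taken arbitrarily small, it remains to show that
\begin{equation}\label{limUk}
 \limsup_{k\to\infty}U^k(t_0,\pi_k\sigma)\le M+\kappa\log m .
\end{equation}

\emph{Step 2: a limiting path.}
We may assume that the upper limit is finite, and we pass to a subsequence that
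attains it. Let $\xi^k$ be $1/k$-optimal curves. Their costs
$\int L^k\,dt$ are bounded, and we may assume that they converge to some $B$. By
\eqref{Lk}, along a subsequence, $\xi^k\to\rho$ in $C([t_0,t_1],H^{-2})$ and
$\dot\xi^k\to\partial_t\rho$ weakly in $L^2(t_0,t_1;H^{-1})$. The distance term in
\eqref{Lk} gives $\rho(t)\in E$ for a.e. $t$, hence for all $t$. Also
$\rho(t_0)=\sigma$. For every $t$ and every trigonometric polynomial $q$,
\[
 \limsup_kF^k(t,\xi^k(t),q)\le F(t,\rho(t),q,\kappa),\qquad
 \limsup_kh^k(\xi^k(t_1))\le h(\rho(t_1)).
\]
Indeed, along a subsequence on which the left side is bounded below, the
maximizers converge to $(t,\rho(t))$, respectively $\rho(t_1)$, and upper
semicontinuity applies. Let $\mathcal Q$ be the union of the spaces
$C([t_0,t_1],V_l)$. By Fatou's lemma,
\begin{equation}\label{dual}
 \int_{t_0}^{t_1}\bigl(\ip{\partial_t\rho}q-F(t,\rho,q,\kappa)\bigr)dt\le B,
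 \qquad q\in\mathcal Q .
\end{equation}

\emph{Step 3: its velocity.}
Taking $q=0$ and using \eqref{coercive} gives $\int I(\rho)\,dt<\infty$. Put
$g:=g(\rho)$, $w^0:=b-cg+2\kappa ag$, and
$B':=B+\int F(t,\rho,0,\kappa)\,dt\ge0$. Then \eqref{dual} reads
\[
 \int\bigl(\ip{\partial_t\rho}q-\ip{R_\rho\nabla q}{w^0}\bigr)dt
 \le B'+\int\|a^{1/2}R_\rho\nabla q\|^2dt .
\]
We replace $q$ by its multiples and apply the Riesz representation theorem. This
gives a field $y$ in the $L^2$-closure of $\{R_\rho\nabla q\colon q\in\mathcal Q\}$
such that the left side equals $2\int\ip{R_\rho\nabla q}{ay}\,dt$ and
$\int\|a^{1/2}y\|^2dt\le B'$. With $w:=w^0+2ay$, we have
$(\rho,w)\in\cX(t_0,t_1,\sigma)$. Identity \eqref{chain} for the test function
$\kappa S$ gives
\[
 \cA(\rho,w)-\kappa\bigl(S(\rho(t_1))-S(\sigma)\bigr)
 =\int\bigl(\|a^{1/2}y\|^2-F(t,\rho,0,\kappa)\bigr)dt\le B .
\]
The left side of \eqref{limUk} is at most $h(\rho(t_1))-B$, and hence at most
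$M+\kappa\log m$.
\end{proof}

The next proposition is the central step.

\begin{proposition}\label{P:lower}
Let $t_0<t_1$, $(\rho,w)\in\cX(t_0,t_1,\sigma)$, and $\eps>0$. Let
$h\colon E\to\R$ be bounded and lower semicontinuous. Then there is
$\psi=\varphi+\kappa S\in\cT^-$, with $\varphi(t,\cdot)$ affine for each $t$, such
that
\[
 \cL\psi>0\ \text{ on }[0,t_1]\times E,\qquad\psi(t_1,\cdot)\le h,\qquad
 \psi(t_0,\sigma)\ge h(\rho(t_1))-\cA(\rho,w)-\eps .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the test function.}
Fix a small $\tau$, take $(\rho^\tau,w^\tau)$ from Lemma \ref{L:approx}, and put
$s:=t_0+\tau$. Let $z^\ast$ be the barycenter of $Z$. For $k\ge2$, define
\[
 \bar\rho:=(1-k^{-2})P_{\tau_k}\rho^\tau+k^{-2}z^\ast,\qquad
 \bar\rho_i\bar v_i:=(1-k^{-2})P_{\tau_k}\bigl(\sqrt{\rho_i^\tau}\,w_i^\tau\bigr),
\]
where $\tau_k\in(0,1/k)$. These functions are smooth on $[t_0,t_1]\times\TT$, and
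\[
 \bar\rho_i>0,\qquad\partial_t\bar\rho_i+\dv(\bar\rho_i\bar v_i)=0,\qquad
 \sum_i\bar\rho_i\bar v_i=0 .
\]
On $[t_0,s]$, we have $\bar v=-\nabla\log\bar\rho$. On $[s,t_1]\times\TT$, the
functions $\bar\rho$, $\bar v_i$, $\nabla\log\bar\rho_i$ converge uniformly as
$k\to\infty$ to $\rho^\tau$, $w^\tau_i/\sqrt{\rho_i^\tau}$, $\nabla\log\rho^\tau_i$.
The last two are understood as $0$ if $\rho_i^\tau\equiv0$.

For $\eta\in E$, consider the relative entropy
\[
 S(\eta\,|\,\bar\rho):=S(\eta)-\ip{\log(m\bar\rho)}\eta
 \ge\tfrac12\|\eta-\bar\rho\|^2 ,
\]
where the bound is Pinsker's inequality. For fixed $k$ and $\tau_k\to0$, the limit
of $S(\sigma\,|\,\bar\rho(t_0))$ is at most $-\log(1-k^{-2})$. We can therefore
choose $\tau_k$ so that $S(\sigma\,|\,\bar\rho(t_0))\le2k^{-2}$. Set
\[
 \psi^k(t,\eta):=\alpha(t)-K(t)S(\eta\,|\,\bar\rho(t))-C_0S(\eta),\qquad
 K(t):=ke^{-\beta t}.
\]
The number $\beta>0$ is fixed in Step 3, independently of $k$. To define $\alpha$,
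put $Q(t,\eta,g,w'):=L(t,\eta,g,w')+C_0\ip g{w'}$ and
$q(t):=Q(t,\rho^\tau(t),g(\rho^\tau(t)),w^\tau(t))$, which is continuous on
$[s,t_1]$. Choose a smooth $\alpha$ with $\alpha'>C_0$ on $[t_0,s]$, $\alpha'>q$ on
$[s,t_1]$, and
\[
 \alpha(t_1)-\alpha(t_0)\le C_0\tau+\int_s^{t_1}q\,dt+\tau,\qquad
 \alpha(t_1)=(h+C_0S)(\rho^\tau(t_1))-\tau .
\]
After a smooth extension of $\log\bar\rho$ in time, $\psi^k\in\cT^-$.

If $I(\eta)=\infty$, then $\cL\psi^k(t,\eta)=+\infty$. Otherwise, put $g:=g(\eta)$
and $r:=g-\sqrt\eta\,\nabla\log\bar\rho$. Let $r':=g-R_\eta\nabla\log\bar\rho$ be
the projection of $r$ onto $Y_\eta$. The field $\zeta$ in \eqref{F} equals
$-Kr'-C_0g$. Integration by parts gives
\[
 \partial_tS(\eta\,|\,\bar\rho(t))
 =\sum_i\int_{\TT}\frac{\eta_i}{\bar\rho_i}\dv(\bar\rho_i\bar v_i)\,dx
 =-\ip r{\sqrt\eta\,\bar v}.
\]
By \eqref{Legendre}, for $t\in[t_0,t_1]$ and every $w'\in L^2$ with
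$w'\in Y_\eta$ a.e.,
\begin{equation}\label{key}
 \cL\psi^k(t,\eta)\ge\alpha'+\beta KS(\eta\,|\,\bar\rho)
 +K\ip r{\sqrt\eta\,\bar v-w'}-Q(t,\eta,g,w').
\end{equation}

\emph{Step 2: the interval $[t_0,s]$.}
Take $w'=-g$. Then $\sqrt\eta\,\bar v-w'=r$, and $Q\le C_0$ by \eqref{C0}. Hence
$\cL\psi^k\ge\alpha'-C_0>0$ for every $k$.

\emph{Step 3: the interval $[s,t_1]$.}
Take $w'=R_\eta\bar v-r'$. Since $\sum_i\sqrt{\eta_i}\,g_i=0$,
\[
 \ip r{\sqrt\eta\,\bar v-w'}=\|r'\|^2-\int_{\TT}
 \Bigl(\sum_i\eta_i\nabla\log\bar\rho_i\Bigr)\cdot
 \Bigl(\sum_j\eta_j\bar v_j\Bigr)dx\ge\|r'\|^2-C_1\|\eta-\bar\rho\|^2 .
\]
Here we used that both sums vanish for $\eta=\bar\rho$. The constant $C_1$ does
not depend on $k$. With $\beta:=2C_1+2$, inequality \eqref{key} gives
\[
 \cL\psi^k(t,\eta)\ge\alpha'(t)
 +K(t)\bigl(\|r'\|^2+\|\eta-\bar\rho(t)\|^2\bigr)-Q(t,\eta,g,w').
\]
Also $Q\le C(1+\|r'\|^2)$, uniformly in $k$. Suppose that
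$\cL\psi^k(t^k,\eta^k)\le0$ along a sequence $k\to\infty$, with
$t^k\in[s,t_1]$ and $t^k\to t$. Since $K\to\infty$, we get $r'\to0$ and
$\eta^k\to\rho^\tau(t)$ strongly. Hence $g\to g(\rho^\tau(t))$ and
$w'\to w^\tau(t)$ strongly, so $Q\to q(t)<\alpha'(t)$. This contradicts
$Q\ge\alpha'(t^k)$. Thus $\cL\psi^k>0$ on $[t_0,t_1]\times E$ for large $k$.

\emph{Step 4: the end points.}
Suppose that $\psi^k(t_1,\eta^k)>h(\eta^k)$ along a sequence $k\to\infty$. Then
$\eta^k\to\rho^\tau(t_1)$ and $(h+C_0S)(\eta^k)<\alpha(t_1)$, which contradicts
lower semicontinuity. So $\psi^k(t_1,\cdot)\le h$ for large $k$. By Lemma
\ref{L:chain},
$\int_s^{t_1}q\,dt=\cA^\tau+C_0\bigl(S(\rho^\tau(t_1))-S(P_\tau\sigma)\bigr)$.
Therefore
\[
 \psi^k(t_0,\sigma)\ge h(\rho^\tau(t_1))-\cA^\tau
 -C_0\bigl(\tau+\omega(\tau)\bigr)-2\tau-2/k .
\]
By Lemma \ref{L:approx}(iii), this is the required bound if we take first $\tau$
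small and then $k$ large.

It remains to cover $[0,t_0]$ when $t_0>0$. By Lemma \ref{L:semi} and compactness,
$\cL\psi^k$ is bounded below, and it is positive on $[t_0-\delta,t_1]\times E$ for
some $\delta>0$. We add to $\psi^k$ a smooth non-decreasing function of $t$ that
vanishes on $[t_0,T]$ and has a large enough derivative on $[0,t_0-\delta]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:equiv}: viscosity implies minimax]
Let $u$ be a viscosity subsolution, and apply Proposition \ref{P:upper} with
$h=u(t_1,\cdot)$. The upper semicontinuous function $u-\psi$ attains its maximum
over $[0,t_1]\times E$. Since $\cL\psi<0$, it does so at time $t_1$. Hence
$u\le\psi$, and letting $\eps\to0$ gives $u(t_0,\sigma)\le M$. By Lemma
\ref{L:compact}, the supremum $M$ is attained. This is \eqref{msub}. For a
viscosity supersolution, Proposition \ref{P:lower} gives \eqref{msuper} in the
same way.
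\end{proof}

This implication also provides the trajectories needed for the converse.

\begin{lemma}\label{L:char}
Let $p\colon[0,T]\times\TT\to\R^m$ and $\kappa\colon[0,T]\to(-\infty,0]$ be smooth.
For every $(t_0,\sigma)$, there is $(\rho,w)\in\cX(t_0,T,\sigma)$ with
\[
 w=b-c\,g(\rho)+2a\bigl(R_\rho\nabla p+\kappa g(\rho)\bigr).
\]
\end{lemma}

\begin{proof}
The triple $(a,\,b+2aR_z\nabla p,\,c-2\kappa a)$ satisfies $\mathbf H(a,b,c)$. So we
may assume that $p=0$ and $\kappa=0$, and also that $f=0$. We claim that $u=0$ is
a viscosity subsolution. Then \eqref{msub} gives a trajectory of zero action, as
required.

To prove the claim, let $\psi=\varphi+\tilde\kappa S\in\cT^+$ have a minimum at
$(t,\eta)$ with $t<T$. Then $\partial_t\psi(t,\eta)\ge0$. Put
$q:=\partial_\rho\varphi(t,\eta)$. By convexity of $S$ and $E$, the profile $\eta$
minimizes $\ip q\cdot+\tilde\kappa S$. Hence
$\eta_i=e^{-q_i/\tilde\kappa}/\sum_je^{-q_j/\tilde\kappa}$. This profile is smooth
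and positive, and $R_\eta\nabla q+\tilde\kappa g(\eta)=0$. So $F=0$ there and
$\cL\psi(t,\eta)\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:equiv}: minimax implies viscosity]
Let $u$ be a minimax subsolution, let $\psi\in\cT^+$, and let $u-\psi$ have a
maximum at $(t_0,\sigma)$ with $t_0<T$. For small $\delta$, take a trajectory
satisfying \eqref{msub} with $t_1=t_0+\delta$. The left side of \eqref{chain} is
non-negative, so $\cL\psi\ge0$ at some point of this trajectory. The actions are
at most $2\sup|u|$. By \eqref{energy}, these points tend to $(t_0,\sigma)$ as
$\delta\to0$. Lemma \ref{L:semi} gives $\cL\psi(t_0,\sigma)\ge0$.

Now let $u$ be a minimax supersolution, let $\psi=\varphi+\kappa S\in\cT^-$, and
let $u-\psi$ have a minimum at $(t_0,\sigma)$ with $t_0<T$. Take the trajectory of
Lemma \ref{L:char} for this $\kappa$ and $p=\partial_\rho\varphi(t_0,\sigma)$. By
\eqref{msuper} and \eqref{chain}, for small $\delta$,
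\[
 \int_{t_0}^{t_0+\delta}\cL\psi(t,\rho(t))\,dt\le\Lambda\int_{t_0}^{t_0+\delta}
 \|\nabla\partial_\rho\varphi(t,\rho(t))-\nabla p\|^2dt=o(\delta).
\]
Lemma \ref{L:semi} gives $\cL\psi(t_0,\sigma)\le0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:minimax}]
Call a trajectory free if $w=b-cg(\rho)$. Free trajectories exist by Lemma
\ref{L:char}, and their action is $-\int f\,dt$. So $U$ is bounded. By Lemma
\ref{L:compact}, $U$ is upper semicontinuous and the supremum in \eqref{U} is
attained. Restricting an optimal trajectory gives \eqref{msub}, and concatenating
trajectories gives \eqref{msuper}. Only lower semicontinuity remains. At time $T$,
it follows by applying \eqref{energy} to free trajectories.

Let $\psi$ be as in Proposition \ref{P:lower} with $t_1=T$. Its gradient
$p=\partial_\rho\varphi$ depends only on $(t,x)$. From any starting point, take
the trajectory of Lemma \ref{L:char} for this $p$ and $\kappa$. The square in
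\eqref{chain} vanishes along it, so $U\ge\psi$ on $[0,T]\times E$. By Proposition
\ref{P:lower}, $U$ is the supremum of such functions on $[0,T)\times E$. It is
therefore strongly lower semicontinuous there.

Finally, let $(s_k,\sigma^k)\to(t_0,\sigma)$ with $t_0<T$, and suppose that
$U(s_k,\sigma^k)\to\ell$. Apply Lemma \ref{L:compact} to free trajectories $\rho^k$
starting from these points. For $t>s_k$, we have
$U(s_k,\sigma^k)\ge U(t,\rho^k(t))-(t-s_k)\sup|f|$. Strong lower semicontinuity
gives $\ell\ge U(t,\rho(t))-(t-t_0)\sup|f|$ for a.e. $t\in(t_0,T)$. By Lemma
\ref{L:chain}, $\rho(t)\to\sigma$ strongly as $t\downarrow t_0$. Hence
$\ell\ge U(t_0,\sigma)$.
\end{proof}

\section{Stability}

From now on, $f=0$ and the coefficients do not depend on $t$. Let $X^n$ be a
Markov chain on a finite set $E_n\subset E$ with jump rates $r_n$, and let
$N_n\to\infty$. Its nonlinear generator is
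\[
 F_n\phi(\rho):=\frac1{N_n}\sum_{\rho'\in E_n}r_n(\rho,\rho')
 \bigl(e^{N_n(\phi(\rho')-\phi(\rho))}-1\bigr).
\]
Convergence of generators is understood as follows.

\smallskip
$\mathbf H(F_n)$: There are functions $S_n\colon E_n\to\R$ with
$\max_{E_n}|S_n-S|\to0$ and the following property. Let
$\psi=\varphi+\kappa S\in\cT^\pm$ and $\psi_n:=\varphi+\kappa S_n$. Suppose that,
along a subsequence, $(t_n,\rho^n)\in[0,T]\times E_n$ tends to $(t,\rho)$ and
$\pm F_n\psi_n(t_n,\rho^n)$ is bounded below. Then, along this subsequence,
$\rho^n\to\rho$ strongly and
\[
 \limsup\,\pm F_n\psi_n(t_n,\rho^n)
 \le\pm F(\rho,\partial_\rho\varphi(t,\rho),\kappa(t)).
\]

\begin{theorem}\label{T:stab}
Assume $\mathbf H(F_n)$. For $h\in C(E)$, put
$u_n(t,\rho):=N_n^{-1}\log\mathbb E_\rho\,e^{N_nh(X^n(T-t))}$. Then
$\max_{[0,T]\times E_n}|u_n-U|\to0$.
\end{theorem}

\begin{proof}
We have $\partial_tu_n+F_nu_n=0$. Let $\psi\in\cT^\pm$. If $\pm(u_n-\psi_n)$ attains
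its maximum at $(t_n,\rho^n)$ with $t_n<T$, then
\begin{equation}\label{dmp}
 \pm(\partial_t\psi_n+F_n\psi_n)(t_n,\rho^n)\ge0 .
\end{equation}
Suppose that $\pm\cL\psi<0$ on $[0,T]\times E$ and $\pm(h-\psi(T,\cdot))\le0$. By
$\mathbf H(F_n)$ and compactness, \eqref{dmp} can hold only for finitely many $n$.
Hence $\pm(u_n-\psi)\le o(1)$ uniformly.

Let $(t_n,\rho^n)\to(t_0,\sigma)$. If $t_0<T$, we apply this observation to the
functions of Propositions \ref{P:upper} and \ref{P:lower} with $t_1=T$. If
$t_0=T$, we apply it to $\varphi\pm(\eps+\eps S+C(T-t))$, where $\varphi$ is
cylindrical, $|\varphi-h|\le\eps\le\kappa_\ast$, and $C$ is large. The upper
barriers are continuous up to an error $\eps\log m$, and the lower ones are
strongly continuous. Thus $\limsup u_n(t_n,\rho^n)\le U(t_0,\sigma)$, and
\begin{equation}\label{strongliminf}
 \liminf u_n(t_n,\rho^n)\ge U(t_0,\sigma)\quad
 \text{if $\rho^n\to\sigma$ strongly.}
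\end{equation}
Since $U$ is continuous, the first inequality gives $u_n\le U+o(1)$ uniformly.

For the opposite bound, use the Stone--Weierstrass theorem to choose a cylindrical
$\varphi$ with $|\varphi-U|\le\eps$. Let $(t_n,\rho^n)$ minimize
$u_n-\varphi+\eps S_n$, and pass to a convergent subsequence. If $t_n=T$, the
minimum is at least $-\eps-o(1)$. If $t_n<T$, then \eqref{dmp} and
$\mathbf H(F_n)$ show that the convergence is strong, and \eqref{strongliminf}
gives the same bound. Hence $u_n\ge U-\eps(2+\log m)-o(1)$ uniformly.
\end{proof}

\section{Applications to large deviations}

\subsection{A general criterion}

Given $\sigma\in E$, define on the Skorokhod space $D([0,T],E)$
\[
 \cI(\rho):=\inf\{\cA(\rho,w)\colon(\rho,w)\in\cX(0,T,\sigma)\},\qquad
 \inf\emptyset:=\infty .
\]
By Lemma \ref{L:compact}, the sublevel sets of $\cI$ are compact. The passage from
Theorem \ref{T:stab} to path space follows \cite{FK}.

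\begin{theorem}\label{T:LDP}
Assume $\mathbf H(F_n)$, and let the initial states $X^n(0)$ be deterministic and
converge to $\sigma$. Then $(X^n)$ satisfies the large deviation principle in
$D([0,T],E)$ with speed $N_n$ and rate function $\cI$.
\end{theorem}

\begin{proof}
Since $\cI$ has compact sublevel sets, it suffices by
\cite[Theorem 1.2.3 and Corollary 1.2.5]{DE} to show that
\begin{equation}\label{Laplace}
 N_n^{-1}\log\mathbb E\,e^{N_n\Phi(X^n)}\to\sup(\Phi-\cI)
\end{equation}
for every bounded Lipschitz $\Phi$.

The maps $h\mapsto u_n$ and $h\mapsto U$ are non-expansive in the supremum norm.
So the convergence in Theorem \ref{T:stab} is uniform over compact sets of $h$.
Suppose first that $\Phi$ is a continuous function of
$\rho(t_1),\dots,\rho(t_l)$. Its sections in the last variable form a compact
subset of $C(E)$. By the Markov property and Theorem \ref{T:stab}, integrating out
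this variable gives, up to $o(1)$, the continuous function of the other variables
defined by \eqref{U} on $[t_{l-1},t_l]$. Induction on $l$ proves \eqref{Laplace}
for such $\Phi$.

Next, let $p$ be smooth and $\psi_n:=\ip p\cdot+\kappa_\ast S_n$. By
$\mathbf H(F_n)$ and \eqref{coercive}, $F_n\psi_n\le C_p$ uniformly in $n$. So
$\exp\bigl(N_n(\psi_n(X^n(t))-C_pt)\bigr)$ is a supermartingale, and
\[
 \mathbb P\Bigl(\sup_{0\le s\le\tau}\ip p{X^n(t+s)-X^n(t)}\ge r\Bigr)
 \le e^{-N_n(r-C_p\tau-C)}
\]
with $C$ independent of $p$. Apply this to large positive and negative multiples
of finitely many Fourier modes. For every $\delta>0$, we obtain
\[
 \lim_{\tau\to0}\limsup_{n\to\infty}\frac1{N_n}\log\mathbb P
 \Bigl(\sup_{|t-s|\le\tau}\|X^n(t)-X^n(s)\|_{H^{-1}}>\delta\Bigr)=-\infty .
\]
Now let $\Phi$ be bounded and Lipschitz, and compose it with piecewise linear
interpolation on a grid of mesh $\tau$. For the composition, \eqref{Laplace} has
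been proved. As $\tau\to0$, the asymptotic error on the left side vanishes by the
last display. The error on the right side vanishes by \eqref{energy}, because only
paths with $\cI\le2\sup|\Phi|$ matter.
\end{proof}

\subsection{Multi-species exchange processes}

Put $K_n$ particles, each of one of $m$ types, at every site of the lattice
$n^{-1}\mathbb Z^d/\mathbb Z^d$, $n\ge2$. Let $\rho_i(x)$ be the fraction of type
$i$ at $x$. Extending $\rho$ as a constant to each cell $x+[0,1/n)^d$ identifies
the configurations with a finite set $E_n\subset E$.

For $i\ne j$ and $1\le l\le d$, let $\mathsf c_{ij}^l=\mathsf c^l_{ji}>0$ and
$\mathsf b^l_{ij}=-\mathsf b^l_{ji}$ be continuous functions on $\TT\times Z$. A
particle of type $i$ at $x$ and a particle of type $j$ at $y=x+\mathbf e_l/n$ are
exchanged at the total rate
\[
 n^2K_n\,\mathsf c^l_{ij}\exp\bigl(\mathsf b^l_{ij}/(2n)\bigr)\,\rho_i(x)\rho_j(y),
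\]
where the coefficients are evaluated at $(x,\rho(x))$. Let $N_n:=K_nn^d$ be the
number of particles. Define $a,b,c$ as in Remark \ref{R:pairs}, with
$a_{ij}=c_{ij}=\operatorname{diag}_l(\mathsf c_{ij}^l)$ and
$b_{ij}=(\mathsf c^l_{ij}\mathsf b^l_{ij})_l$.

\begin{proposition}\label{P:gen}
If $K_n/n^2\to\infty$, then $\mathbf H(F_n)$ holds.
\end{proposition}

The proof is in Appendix \ref{S:app}. Together with Theorem \ref{T:LDP}, it gives
the following result.

\begin{theorem}\label{T:exchange}
Let $K_n/n^2\to\infty$, and let the initial configurations be deterministic and
converge weakly to $\sigma\in E$. Then the exchange processes satisfy the large
deviation principle in $D([0,T],E)$ with speed $K_nn^d$ and rate function $\cI$.
\end{theorem}

The zeros of $\cI$ are the weak solutions with $\rho(0)=\sigma$ and
$\int_0^TI(\rho)\,dt<\infty$ of
\[
 \partial_t\rho_i=\sum_{j\ne i}\sum_{l=1}^d\partial_l\Bigl(\mathsf c^l_{ij}
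 \bigl(\rho_j\partial_l\rho_i-\rho_i\partial_l\rho_j
 -\mathsf b^l_{ij}\rho_i\rho_j\bigr)\Bigr),\qquad i=1,\dots,m .
\]
In particular, every neighborhood of every such solution has probability
$e^{-o(N_n)}$, whether or not the solution is unique.

\appendix
\section{Proof of Proposition \ref{P:gen}}\label{S:app}

Write $K=K_n$ and $N=N_n$, and define
\[
 S_n(\rho):=\log m+\frac1N\sum_x\log\frac{\prod_i(K\rho_i(x))!}{K!}.
\]
The standard bounds for multinomial coefficients give
$|S_n-S|\le m\log(K+1)/K$. Take $\psi\in\cT^\pm$ and $(t_n,\rho^n)\to(t,\rho)$ as
in $\mathbf H(F_n)$. Put $\kappa:=\kappa(t_n)$, $\beta:=2\kappa-1$, and
$p:=\partial_\rho\varphi(t,\rho)$. Then $\frac12\le|\beta|<1$ for the upper sign
and $|\beta|>1$ for the lower sign. All error terms below are uniform in $x$.

Fix $x$, $l$, and $i<j$. Let $y=x+\mathbf e_l/n$ and
\[
 A:=\rho_i^n(x)\rho^n_j(y),\qquad B:=\rho^n_j(x)\rho^n_i(y),\qquad
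 \nu:=\mathsf b^l_{ij}/(2n).
\]
Let $A^+$ and $B^+$ be the same products with $1/K$ added to each factor. The two
opposite exchanges multiply $e^{NS_n}$ by $B^+/A$ and $A^+/B$, respectively. By
Taylor's formula, they change $N\varphi$ by $\theta+O(1/N)$ and $-\theta+O(1/N)$,
where $n\theta=\partial_l(p_i-p_j)(x)+o(1)$. Hence
\begin{gather*}
 F_n\psi_n(t_n,\rho^n)=n^{-d}\sum_{x,\,l,\,i<j}\mathsf c^l_{ij}\,n^2\,\mathsf G,\\
 \mathsf G:=A^{1-\kappa}(B^+)^\kappa e^{\theta+\nu+O(1/N)}
 +B^{1-\kappa}(A^+)^\kappa e^{-\theta-\nu+O(1/N)}-Ae^\nu-Be^{-\nu}.
\end{gather*}

Put $\hat A:=A+3/K\ge A^+$ and $\hat B:=B+3/K\ge B^+$. Let $\hat{\mathsf G}$ be
obtained from $\mathsf G$ by replacing $A,A^+$ with $\hat A$, replacing $B,B^+$
with $\hat B$, and deleting the terms $O(1/N)$. Write $\hat A=\mu^2e^{-2r}$ and
$\hat B=\mu^2e^{2r}$ with $\mu>0$. Then
\[
 \hat{\mathsf G}=4\mu^2\sinh^2\Bigl(\beta r+\frac{\theta+\nu}2\Bigr)
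 -4\mu^2\sinh^2\Bigl(r-\frac\nu2\Bigr).
\]
Let $\Gamma(s):=2\mu\sinh(r+s)=\hat B^{1/2}e^s-\hat A^{1/2}e^{-s}$. Convexity of
$\sinh$ on $[0,\infty)$ gives $\pm\sinh^2(\beta s)\le\pm\beta^2\sinh^2s$, which is
a form of the Stroock--Varopoulos inequality. Therefore
\[
 \pm\hat{\mathsf G}\le\pm\mathsf D,\qquad
 \mathsf D:=\beta^2\,\Gamma\Bigl(\frac{\theta+\nu}{2\beta}\Bigr)^2
 -\Gamma\Bigl(-\frac\nu2\Bigr)^2 .
\]
We claim that
\begin{equation}\label{GD}
 \pm\mathsf G\le\pm\mathsf D+C/K .
\end{equation}
For $\kappa>0$, monotonicity gives $\mathsf G\le\hat{\mathsf G}+C/K$, and the claim
follows. Let $\kappa<0$, and note that $\kappa$ stays in a compact subset of
$(-\infty,0)$. Let $M\ge2$. If $\hat A>M\hat B$, then $A\ge\hat A/2$ and
$A^{1-\kappa}(B^+)^\kappa\ge2^{\kappa-1}M^{|\kappa|}\hat A$. The negative terms of
$\mathsf G$, and also $|\mathsf D|$, are then at most $C\hat A$ in size. So
$\mathsf G\ge\mathsf D$ if $M$ is fixed large enough. The case $\hat B>M\hat A$ is
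symmetric. In the remaining case, $\hat A^{1-\kappa}\hat B^\kappa$ is bounded, and
\[
 A^{1-\kappa}(B^+)^\kappa\ge A^{1-\kappa}\hat B^\kappa
 \ge\hat A^{1-\kappa}\hat B^\kappa-3(1-\kappa)M^{|\kappa|}/K .
\]
The same holds with $A$ and $B$ interchanged. Thus
$\mathsf G\ge\hat{\mathsf G}-C/K$, and \eqref{GD} is proved.

Define the discrete gradients
$g^n_{i,l}(x):=2n\bigl(\sqrt{\rho^n_i(y)}-\sqrt{\rho^n_i(x)}\bigr)$ and
\[
 g^n_{ij,l}:=\sqrt{\rho^n_j(x)}\,g^n_{i,l}-\sqrt{\rho^n_i(x)}\,g^n_{j,l}
 =2n\bigl(\sqrt B-\sqrt A\bigr).
\]
The vectors $\sqrt{\rho^n(x)}$ and $\sqrt{\rho^n(y)}$ have unit length and inner
product $\gamma\in[0,1]$. By Lagrange's identity,
\begin{equation}\label{Lagrange}
 \sum_{i<j}(g^n_{ij,l})^2=4n^2(1-\gamma^2)\ge4n^2(1-\gamma)
 =\frac12\sum_i(g^n_{i,l})^2 .
\end{equation}
Put $W:=(\sqrt A+\sqrt B)/2$. Since $n/\sqrt K\to0$, we have
$n\Gamma(s/n)=\frac12g^n_{ij,l}+2sW+o(1)$ for bounded $s$. Hence
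\begin{equation}\label{nD}
 n^2\mathsf D=\Bigl(\tfrac\beta2g^n_{ij,l}
 +W\bigl(\partial_l(p_i-p_j)+\tfrac12\mathsf b^l_{ij}\bigr)+o(1)\Bigr)^2
 -\Bigl(\tfrac12g^n_{ij,l}-\tfrac12W\mathsf b^l_{ij}+o(1)\Bigr)^2 .
\end{equation}
This is a quadratic polynomial in $g^n_{ij,l}$ with bounded coefficients. Its
leading coefficient is $\kappa(\kappa-1)$, and $\pm\kappa(\kappa-1)$ is negative and
bounded away from zero.

By assumption, $\pm F_n\psi_n(t_n,\rho^n)$ is bounded below. By
\eqref{GD}--\eqref{nD} and $n^2/K\to0$, the piecewise constant fields $g^n$ are
bounded in $L^2$. The Kolmogorov--Riesz theorem then shows that
$\sqrt{\rho^n}\to\sqrt\rho$ strongly. It follows that $I(\rho)<\infty$ and
$g^n\to g(\rho)$ weakly. The coefficients in \eqref{nD} and the functions
$\mathsf c^l_{ij}$ converge boundedly in measure, with $W\to\sqrt{\rho_i\rho_j}$.
Let $\zeta:=R_\rho\nabla p+\kappa(t)g(\rho)$, so that, in the notation of Remark
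\ref{R:pairs},
$\zeta_{ij,l}=\sqrt{\rho_i\rho_j}\,\partial_l(p_i-p_j)+\kappa(t)g_{ij,l}$. Weak
lower semicontinuity of the $L^2$ norm gives
\[
 \limsup\,\pm F_n\psi_n(t_n,\rho^n)\le\pm\sum_{l,\,i<j}\int_{\TT}
 \mathsf c^l_{ij}\,\zeta_{ij,l}\bigl(\zeta_{ij,l}
 +\sqrt{\rho_i\rho_j}\,\mathsf b^l_{ij}-g_{ij,l}\bigr)dx .
\]
The right side equals $\pm F(\rho,p,\kappa(t))$. \qed

\end{document}
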